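\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\n}[1]{\|#1\|}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\Shrink}{\textsc{Shrink}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Diag}{Diag}

\title{\textbf{Adaptive coordinatewise stepsizes that match\\ the best diagonal preconditioner}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

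\begin{abstract}
We ask whether a gradient method can be as fast as Nesterov's method with the
best diagonal preconditioner, without being told that preconditioner. We answer
affirmatively, up to logarithmic factors, for convex quadratics and for every
convex function whose curvature is bounded by a matrix that we can multiply by.
The method keeps one stepsize per coordinate, limits its growth, and corrects it
using observed gradient differences. In particular, it solves a positive
definite linear system with $\tO(\sqrt{\kappa_*})$ matrix-vector products, where
$\kappa_*$ is the smallest condition number attainable by diagonal scaling. The
best dimension-free bound previously known to us is $\tO(\kappa_*)$. We also
prove that our guarantee for convex functions fails for every randomized
first-order method once the bounding matrix is taken away.
\end{abstract}

\section{Intro}

We consider the problem
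\[\min_{x\in\R^d} f(x)\]
with a convex differentiable $f$. We call a positive semidefinite matrix $H$ a
\emph{majorant} of $f$ if
\begin{equation}\label{eq:major}
  f(y)\le f(x)+\lr{\nabla f(x),y-x}+\tfrac12\n{y-x}_H^2\qquad\forall x,y,
\end{equation}
where $\n{w}_H^2=\lr{Hw,w}$. We access $H$ through products $w\mapsto Hw$. For
logistic regression with a data matrix $X$ one can take $H=\frac14X^\top X$. For
a quadratic $f$ one takes the Hessian, and then a product is just a gradient
difference, $Hw=\nabla f(x+w)-\nabla f(x)$.

Badly scaled variables call for a separate stepsize in each coordinate. If we
are handed a diagonal matrix $D\succeq H$, then Nesterov's method with stepsizes
$1/D_{jj}$ gives
\begin{equation}\label{eq:goal}
  f(y^k)-f(u)=\cO\left(\frac{\n{u-x^0}_D^2}{k^2}\right)\qquad\forall u.
\end{equation}
For a quadratic with $H\succ0$, restarts then give the complexity
$\cO(\sqrt{\kappa_*}\log\frac1\e)$ under the best choice of $D$, where
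\[\kappa_*=\min\{\kappa\colon\ \kappa^{-1}D\preceq H\preceq D\ \text{ for some diagonal } D\}.\]
The trouble is that nobody hands us this $D$. Here are the available ways around
it; Section~\ref{sec:lit} has further references. The notation $\tO$ hides
logarithmic factors.

\paragraph{Jacobi scaling.} The diagonal of $H$ is the usual substitute for $D$.
It yields a condition number of at most $\kappa_*^2$, and this estimate is
tight~\cite{JLM}. The resulting bound for conjugate gradients is
$\tO(\kappa_*)$ products.

\paragraph{Computing $D$ first.} The best $D$ solves a semidefinite program. The
algorithm of~\cite{JLM} approximates it with $\tO(\kappa_*^{3/2})$ products,
which is far more than we want to spend on the whole problem.

\paragraph{Learning $D$ on the way.} Multidimensional backtracking~\cite{KPSH}
needs $\tO(\sqrt d\,\kappa_*)$ accepted steps and $\tO(d)$ rejected ones. Online
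scaling~\cite{GCYU} attains $\cO(\kappa_*\log\frac1\e)$ asymptotically. Both
cover nonquadratic functions, but neither bound is accelerated.

\paragraph{Adagrad-type methods.} Accelerated diagonal versions of
Adagrad~\cite{ENV} give \eqref{eq:goal}, up to logarithms, with
$R_\infty^2\tr D$ in the numerator, where $R_\infty$ is the $\ell_\infty$
diameter of the domain. This can be $d$ or more times larger than
$\n{u-x^0}_D^2$.

\begin{center}
  \textsc{Contribution}
\end{center}

Our method resembles the adaptive gradient method of Malitsky and
Mishchenko~\cite{MM20,MM23}. Its scalar stepsize may grow only at a controlled
speed, and it is cut when a gradient difference reveals high curvature. These
two rules make a Lyapunov energy decrease although the smoothness constant is
never used. We too use gradient differences, for a vector of stepsizes, and
\begin{itemize}
\item obtain \eqref{eq:goal} for \emph{all} diagonal $D\succeq H$ at once, up to
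  logarithmic factors (Theorem~\ref{th:main});
\item reduce the number of products needed for a linear system from
  $\tO(\kappa_*)$ to $\tO(\sqrt{\kappa_*})$, with no knowledge of $\kappa_*$
  (Theorem~\ref{th:linear} and Corollary~\ref{cor:system});
\item show that without a majorant the first result is impossible for
  nonquadratic $f$ (Theorem~\ref{th:lower}).
\end{itemize}
The method never computes a good preconditioner. Its stepsizes only have to be
good for the directions in which the iterates actually move, and this turns out
to be much cheaper to arrange.

\paragraph{Outline.} Section~\ref{sec:idea} explains informally what is lost in
passing from one stepsize to many, and how we repair it. Section~\ref{sec:method}
states the method and proves its rate. Section~\ref{sec:linear} derives linear
convergence and treats more general preconditioners. Section~\ref{sec:lit}
discusses related work and the limits of our results. The lower bound is proved
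in the Appendix.

\subsection{Preliminaries}

Products, quotients, powers and inequalities between vectors are coordinatewise,
so $\lr{q,g^2}=\sum_jq_jg_j^2$. The vector of ones is $\one$. We use $0/0=0$ and
exact arithmetic.

Throughout, $H$ is a majorant of $f$, and we know an integer $m\ge2$ such that
\begin{equation}\label{eq:norm}
  H_{jj}\ge1\quad\forall j,\qquad \max\{d,\n H\}\le2^{m-1}.
\end{equation}
This is only a normalization, since \eqref{eq:goal} and $\kappa_*$ are invariant
under diagonal changes of variables. If the diagonal of $H$ is known and
positive, we rescale it to $\one$. Then $\n H\le\tr H=d$, and $m=\cO(\log d)$
works. If we only know bounds $0<\ell\le\min_jH_{jj}$ and $\n H\le L$, then a
scalar rescaling gives \eqref{eq:norm} with $m=\cO(\log(dL/\ell))$.

We need two standard facts. The Lieb--Thirring inequality~\cite{LT} says that
for positive semidefinite $M,B$ and an integer $r\ge1$,
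\begin{equation}\label{eq:LT}
  \tr\,(BMB)^r\le\tr\,(B^rM^rB^r).
\end{equation}
Also, a chi-squared variable with $b$ degrees of freedom
satisfies~\cite[Chapter 2]{W}
\begin{equation}\label{eq:chi}
  \mathbb P\left(|\chi_b^2/b-1|>\tfrac12\right)\le2e^{-b/32}.
\end{equation}

\section{From one stepsize to many}\label{sec:idea}

The basic stepsize rule in~\cite{MM23} reads
\[\alpha_k=\min\left\{\sqrt{1+\frac{\alpha_{k-1}}{\alpha_{k-2}}}\;\alpha_{k-1},\
  \frac{\n{x^k-x^{k-1}}}{\sqrt2\,\n{\nabla f(x^k)-\nabla f(x^{k-1})}}\right\}.\]
The first bound controls growth and the second reacts to observed curvature. Two
questions arise when the stepsize becomes a vector. Do gradients still tell us
enough? And when they reveal high curvature, which coordinates should be slowed
down?

\paragraph{First question.} For a general convex function the answer is no. Many
coordinates may hide steep walls, and a gradient may show only one wall at a
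time.

\begin{theorem}\label{th:lower}
Let $d\ge32$ and $K\le(\lfloor d/16\rfloor-2)/\log_2d$. Consider any randomized
method that evaluates $(f,\nabla f)$ at $K$ points and returns $\hat x$. There
exist a $1$-strongly convex $f$, a diagonal majorant $D$ of $f$ with
$I\preceq D\preceq(1+d^3)I$, and a point $u\ne0$ such that, with probability at
least $\frac12$,
\[f(\hat x)-f(u)\ge\tfrac1{32}\n u_D^2.\]
\end{theorem}

Thus, starting from $x^0=0$, almost $d$ gradients are needed for what
\eqref{eq:goal} achieves in $\cO(1)$ steps. A majorant removes this obstacle. It
lets us look for high curvature in all coordinates at once, before we step into
it.

\paragraph{Second question.} For $q,V\in\R^d_+$ and $Q=\Diag(q)$, define
\[\la(q)=\la_{\max}(Q^{1/2}HQ^{1/2}),\qquad
  \sigma(V)=\max\{\lr{q,V}\colon q\ge0,\ \la(q)\le1\}.\]
A vector of stepsizes $q$ is \emph{safe} if $\la(q)\le1$. In general there is no
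largest safe vector, so coordinates compete with each other. The function
$\sigma$ measures a vector against all safe choices simultaneously. We never
compute it.

\begin{lemma}\label{lem:basic}
The functions $\la$ and $\sigma$ are monotone, positively homogeneous and
subadditive on $\R_+^d$. Moreover,
\begin{enumerate}[(i)]
\item $\max_jq_j\le\la(q)$, \ $\la(2^{1-m}\one)\le1$, \ and \
  $\lr{q,V}\le\la(q)\sigma(V)$;
\item $\sigma((Hw)^2)\le\lr{Hw,w}$ for all $w$;
\item $\n\theta_{D^{-1}}^2\le\sigma(\theta^2)$ for all $\theta$ and all diagonal
  $D\succeq H$;
\item if $\alpha$ is safe and $g=\nabla f(x)$, then
  $f(x-\alpha g)\le f(x)-\frac12\lr{\alpha,g^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\la(q)=\la_{\max}(H^{1/2}QH^{1/2})$, and $\sigma$ is a maximum of linear
functions with nonnegative coefficients. This gives the first sentence. Item (i)
follows from \eqref{eq:norm} and homogeneity. For a safe $q$,
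\[\lr{q,(Hw)^2}=\lr{H^{1/2}QH^{1/2}\,H^{1/2}w,\ H^{1/2}w}\le\lr{Hw,w},\]
which is (ii). The diagonal of $D^{-1}$ is safe, which gives (iii). Finally,
$\n{\alpha g}_H^2\le\la(\alpha)\lr{\alpha,g^2}$, so \eqref{eq:major} implies (iv).
\end{proof}

Item (ii) is where gradient differences enter. It bounds $\sigma$ of a squared
gradient difference by a number that we observe.

We settle the competition between coordinates as follows. Let $\theta$ be a
weighted sum of past negative gradients. Let $V\ge0$ be a second vector, with
$\theta_j=0$ whenever $V_j=0$. Every pair $(\theta,V)$ below has this property.
To such a pair we attach
\begin{equation}\label{eq:pq}
  s=\frac{\theta^2}{V},\qquad p=s^{m-1},\qquad q=s^m,\qquad
  \Phi(\theta,V)=\frac1{2m}\lr{p,\theta^2}+\frac12\sigma(V).
\end{equation}
The method moves to $x^0+p\theta$, so $p$ is its vector of stepsizes. The vector
$q$ is a close relative that is more convenient to test. Considering the cases
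$s_j\ge\frac12$ and $s_j<\frac12$, we see that $p\le2q+2^{1-m}\one$. Hence
\begin{equation}\label{eq:ptoq}
  \la(p)\le2\la(q)+1.
\end{equation}
A coordinate that is pushed persistently in one direction earns a larger
stepsize. Increasing $V_j$ takes it away, and because of the exponent $m$, a
factor of $1+\frac1m$ in $V_j$ is enough to halve $q_j$.

Both bounds of the scalar rule have analogues in additions to $V$. To control growth,
we add $4m\Delta^2$ to $V$ whenever we add $\Delta$ to $\theta$. To react to
curvature, we add a multiple of a squared gradient difference. The function
$\Phi$ accounts for both, and it plays the role that
$\frac12\n\theta_{D^{-1}}^2$ would play if $D$ were known.

\section{Adaptive diagonal method}\label{sec:method}

We first describe how curvature is observed. Fix a failure probability
$\eta\in(0,1)$. A \emph{probe} at $q$ draws independent standard Gaussian vectors
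$\xi_1,\dots,\xi_b\in\R^d$ and computes
\begin{equation}\label{eq:probe}
\begin{gathered}
  w_l=(QH)^{m-1}Q^{1/2}\xi_l,\qquad h_l=Hw_l,\\
  v=\frac1b\sum_{l=1}^bh_l^2,\qquad c=\frac1b\sum_{l=1}^b\lr{h_l,w_l},\qquad
  \Lambda=\frac{\lr{q,v}}{c}.
\end{gathered}
\end{equation}
The $n$-th probe of the entire computation uses
$b=\lceil32\ln(8dn^2/\eta)\rceil$, and it costs $mb$ products. The number
$\Lambda$ is the curvature of the pairs $(w_l,h_l)$, measured in the metric of
the current stepsizes.

Algorithm~\ref{alg:shrink} increases $V$ until the observed curvature is small.
In it, a \emph{weighted median} is a number $t$ for which each of the sets
\[S_-=\{j\colon q_jv_j>0,\ V_j\le tv_j\},\qquad
  S_+=\{j\colon q_jv_j>0,\ V_j\ge tv_j\}\]
carries at least half of the sum $\sum_jq_jv_j$. Algorithm~\ref{alg:main} calls
this routine twice per iteration. The first call finds stepsizes for a single
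gradient step, and the second corrects the stepsizes that we keep between
iterations.

\begin{algorithm}[ht]
\caption{$\Shrink(\theta,V)$}\label{alg:shrink}
\begin{algorithmic}[1]
\LOOP
\STATE compute $p,q$ from $(\theta,V)$ by \eqref{eq:pq}, and $v,c,\Lambda$ by a probe at $q$
\STATE record the candidate $p/(11\max\{\Lambda,11\})$
\IF{$\Lambda\le11$}
\RETURN $V$, and the recorded candidate $\alpha$ with the largest $\lr{\alpha,\theta^2}$
\ENDIF
\STATE $V\leftarrow V+\frac tm\,v$, where $t$ is a weighted median
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{Adaptive diagonal method}\label{alg:main}
\begin{algorithmic}[1]
\STATE \textbf{Input:} $x^0\in\R^d$. Set $y^0=x^0$, $\theta^0=V^0=0$, $A_0=0$, $C=5\cdot10^6$
\FOR{$k=0,1,\dots$}
\STATE $a_k=\dfrac{k+1}{Cm^2}$, \quad $A_{k+1}=A_k+a_k$
\STATE $z^k=x^0+p^k\theta^k$, where $p^k$ is attached to $(\theta^k,V^k)$ by \eqref{eq:pq}
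\STATE $x^k=(A_ky^k+a_kz^k)/A_{k+1}$, \quad $g^k=\nabla f(x^k)$
\STATE $y^{k+1}=x^k-\alpha^kg^k$, where $\alpha^k$ is returned by $\Shrink\bigl(g^k,\frac12(g^k)^2\bigr)$
\STATE $\theta^{k+1}=\theta^k-a_kg^k$
\STATE $V^{k+1}$ is returned by $\Shrink\bigl(\theta^{k+1},V^k+4ma_k^2(g^k)^2\bigr)$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

We begin with two properties of $\Phi$. The first says that it dominates every
diagonal metric.

\begin{lemma}\label{lem:dominate}
For every pair $(\theta,V)$, it holds that $2\Phi(\theta,V)\ge\sigma(\theta^2)$.
\end{lemma}
\begin{proof}
Let $\bar q$ be safe, so that $\bar q\le\one$ by Lemma~\ref{lem:basic}(i). If
$V_j>0$, the weighted AM--GM inequality gives
\[\frac1m\,\frac{\theta_j^{2m}}{V_j^{m-1}}+\frac{m-1}m\,V_j\bar q_j
  \ \ge\ \theta_j^2\,\bar q_j^{\,(m-1)/m}\ \ge\ \theta_j^2\bar q_j.\]
Summing over $j$, we get
$\frac1m\lr{p,\theta^2}+\sigma(V)\ge\lr{\bar q,\theta^2}$. It remains to maximize
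over $\bar q$.
\end{proof}

The second is our growth bound. It also shows that $\Phi$ behaves like a smooth
function with gradient $p\theta$.

\begin{lemma}\label{lem:growth}
Suppose that the pair $(\theta,V)$ has $\la(q)\le55$. For $\Delta\in\R^d$, let
$\theta'=\theta+\Delta$ and $V'=V+4m\Delta^2$, and let $q'$ be attached to
$(\theta',V')$. Then $\la(q')\le606$ and
\[\Phi(\theta',V')\le\Phi(\theta,V)+\lr{p\theta,\Delta}+1000\,m\,\sigma(\Delta^2).\]
\end{lemma}
\begin{proof}
We work in one coordinate and drop its index. Let $\bar s=s+\frac1{4m}$. By the
Cauchy--Schwarz inequality, $(\theta+\Delta)^2\le\bar s\,V'$. If $s\ge\frac14$,
then $\bar s\le(1+\frac1m)s$, so $\bar s^m\le eq$ and
$\bar s^{m-1}\le eq/s\le11q$. If $s<\frac14$, then $\bar s<\frac12$. In both
cases
\begin{equation}\label{eq:sbar}
  q'\le\bar s^m\le\bar q\quad\text{and}\quad\bar s^{m-1}\le\bar q,
  \qquad\text{where }\bar q=11q+2^{1-m}.
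\end{equation}
As a vector, $\bar q$ satisfies $\la(\bar q)\le11\cdot55+1=606$. This proves the
first claim.

Now let $\varphi(\theta,V)=\theta^{2m}/(2mV^{m-1})=p\theta^2/(2m)$. We claim that
\begin{equation}\label{eq:onedim}
  \varphi(\theta',V')\le\varphi(\theta,V)+p\theta\Delta+\tfrac32m\bar q\Delta^2.
\end{equation}
We may assume $\Delta\ne0$, so that $V'>0$. The second derivative of
$\varphi(\cdot,V')$ at $\zeta$ equals $(2m-1)(\zeta^2/V')^{m-1}$. For $\zeta$
between $\theta$ and $\theta'$ it is at most $2m\bar s^{m-1}\le2m\bar q$. With
$\tilde p=(\theta^2/V')^{m-1}\le p$, Taylor's formula gives
\begin{align*}
  \varphi(\theta',V')&\le\frac{\tilde p\theta^2}{2m}+\tilde p\theta\Delta+m\bar q\Delta^2\\
  &=\varphi(\theta,V)+p\theta\Delta
    -(p-\tilde p)\Bigl(\frac{\theta^2}{2m}+\theta\Delta\Bigr)+m\bar q\Delta^2.
\end{align*}
Since $\frac{\theta^2}{2m}+\theta\Delta\ge-\frac m2\Delta^2$ and
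$0\le p-\tilde p\le\bar s^{m-1}\le\bar q$, we obtain \eqref{eq:onedim}.

We sum \eqref{eq:onedim} over the coordinates and use
$\lr{\bar q,\Delta^2}\le606\,\sigma(\Delta^2)$. We also have
$\frac12\sigma(V')\le\frac12\sigma(V)+2m\sigma(\Delta^2)$. The total coefficient
of $m\sigma(\Delta^2)$ is $909+2\le1000$.
\end{proof}

Next we turn to the probes. For a given $q$, let
\[M=Q^{1/2}HQ^{1/2},\qquad\pi_j=(M^{2m})_{jj},\qquad\tau(q)=\tr M^{2m}=\sum_j\pi_j.\]
We call a probe \emph{accurate} if
\begin{equation}\label{eq:accurate}
  \tfrac12\pi_j\le q_jv_j\le\tfrac32\pi_j\quad\forall j,\qquad
  c\le\tfrac32\tr M^{2m-1}.
\end{equation}

\begin{lemma}\label{lem:probe}
Every probe satisfies $\sigma(v)\le c$ and $\Lambda\le\la(q)$. An accurate probe
also satisfies $\la(q)\le5\Lambda$. With probability at least $1-\eta$, all
probes are accurate.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:basic}(ii) and subadditivity give $\sigma(v)\le c$. Hence
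$\lr{q,v}\le\la(q)c$, that is, $\Lambda\le\la(q)$.

For the second claim we may assume $M\ne0$. By H\"older's inequality,
$\tr M^{2m-1}\le d^{1/(2m)}\tau^{1-1/(2m)}$. Using \eqref{eq:accurate},
$\tau\ge\la(q)^{2m}$ and $d\le2^m$, we get
\[\Lambda\ge\frac{\tau}{3\tr M^{2m-1}}\ge\frac13\Bigl(\frac\tau d\Bigr)^{1/(2m)}
  \ge\frac{\la(q)}{3\sqrt2}\ge\frac{\la(q)}5.\]

Finally, condition on everything before the $n$-th probe. Since
$w_l=Q^{1/2}M^{m-1}\xi_l$, we have $Q^{1/2}h_l=M^m\xi_l$ and
$\lr{h_l,w_l}=\lr{M^{2m-1}\xi_l,\xi_l}$. Thus $q_jv_j$ is distributed as
$\pi_j\chi^2_b/b$. In an eigenbasis of $M$, the number $c$ is a combination of
$d$ variables distributed as $\chi_b^2/b$, whose coefficients are the eigenvalues
of $M^{2m-1}$. By \eqref{eq:chi}, the probe is inaccurate with probability at
most $4de^{-b/32}\le\eta/(2n^2)$. These numbers sum to less than $\eta$.
\end{proof}

The next lemma explains the weighted median. The coordinates in $S_+$ hardly
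change, and so the decrease of the first term of $\Phi$ pays for the increase of
the second. The coordinates in $S_-$ lose at least half of $q_j$, and so the
curvature goes down in many directions at once.

\begin{lemma}\label{lem:round}
Consider one update $V^+=V+\frac tmv$ of Algorithm~\ref{alg:shrink}, and let
$q^+$ be attached to $(\theta,V^+)$. Then
\begin{enumerate}[(i)]
\item $\Phi(\theta,V^+)\le\Phi(\theta,V)$;
\item $\sigma(V^+)\le\sigma(V)+\dfrac{2\lr{p,\theta^2}}{m\Lambda}$;
\item $\tau(q^+)\le\frac67\tau(q)$, provided that the probe is accurate.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W=\lr{q,v}=\Lambda c$, and recall that $\Lambda>11$. By
Lemma~\ref{lem:probe},
\begin{equation}\label{eq:cost}
  \sigma(V^+)-\sigma(V)\le\frac{tc}m=\frac{tW}{m\Lambda}.
\end{equation}
We always have $q^+\le q$. Since $2\le(1+\frac1m)^m\le e$, we also have
\[q_j^+\ge q_j/e\quad\text{for }j\in S_+,\qquad
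  q_j^+\le q_j/2\quad\text{for }j\in S_-.\]

(i) If $\theta_j\neq0$, the function $\varphi(\theta_j,\cdot)$ from the proof of
Lemma~\ref{lem:growth} is convex, with derivative $-\frac{m-1}{2m}q_j^+$ at
$V_j^+$. If $\theta_j=0$, it vanishes and $q_j^+=0$. Therefore the first term of
$\Phi$ decreases by at least
\[\frac{m-1}{2m}\lr{q^+,V^+-V}\ \ge\ \frac14\cdot\frac t{em}\sum_{j\in S_+}q_jv_j
  \ \ge\ \frac{tW}{8em}.\]
By \eqref{eq:cost}, the second term increases by at most $tW/(22m)$, and
$8e<22$.

(ii) We have $\frac12tW\le\sum_{j\in S_+}tv_jq_j\le\lr{q,V}=\lr{p,\theta^2}$. Now
apply \eqref{eq:cost}.

(iii) The matrix that corresponds to $q^+$ is $BMB$, where
$B=\Diag(\sqrt{q^+/q})$. By \eqref{eq:LT},
\[\tau(q^+)\le\sum_j\Bigl(\frac{q_j^+}{q_j}\Bigr)^{2m}\pi_j
  \le\tau(q)-\frac{15}{16}\sum_{j\in S_-}\pi_j.\]
By \eqref{eq:accurate},
$\sum_{j\in S_-}\pi_j\ge\frac23\cdot\frac W2\ge\frac16\tau(q)$. It remains to
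note that $\frac{15}{96}>\frac17$.
\end{proof}

\begin{lemma}\label{lem:shrink}
Suppose that all probes are accurate, and that \Shrink{} starts from a pair with
$\la(q)\le\la_0$, where $\la_0\ge1$. Then it stops after at most
$2+7m(1+2\ln\la_0)$ probes. It does not increase $\Phi$, its final pair has
$\la(q)\le55$, and all its candidates are safe.
\end{lemma}
\begin{proof}
Initially $\tau\le d\la_0^{2m}$. An update takes place only if
$\la(q)\ge\Lambda>11$, and in that case $\tau>1$. Since $\ln\frac76>\frac17$,
Lemma~\ref{lem:round}(iii) allows at most $1+7(\ln d+2m\ln\la_0)$ updates. There
is one more probe than there are updates, and $\ln d\le m$.

The claim about $\Phi$ is Lemma~\ref{lem:round}(i). At the end,
$\la(q)\le5\Lambda\le55$. In every round, \eqref{eq:ptoq} gives
$\la(p)\le10\Lambda+1\le11\max\{\Lambda,11\}$, so the candidate is safe.
\end{proof}

Lemma~\ref{lem:growth} charges $\sigma(\Delta^2)$ for each change of $\theta$.
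The gradient step has to pay this, so it must compete with the best safe
stepsizes for the current gradient.

\begin{lemma}\label{lem:descent}
Suppose that all probes are accurate, and let $g=\nabla f(x)$. Then
$\Shrink(g,\frac12g^2)$ makes at most $25m^2$ probes, and its output $\alpha$
satisfies
\[f(x-\alpha g)\le f(x)-\frac{\sigma(g^2)}{2400\,m}.\]
\end{lemma}
\begin{proof}
Initially $q\le2^m\one$, so we can take $\la_0=4^m$ in Lemma~\ref{lem:shrink}.
The number of probes is at most $2+7m+20m^2\le25m^2$.

Let $G=\lr{\alpha,g^2}$, the largest value among the candidates. In a round with
an update, $\lr{p,g^2}\le11\Lambda G$. By Lemma~\ref{lem:round}(ii), $\sigma(V)$
then increases by at most $22G/m$. In the last round, $\lr{p,g^2}\le121G$. We
apply Lemma~\ref{lem:dominate} to the final pair and recall that initially
$\sigma(V)=\frac12\sigma(g^2)$:
\[\sigma(g^2)\le\frac1m\lr{p,g^2}+\sigma(V)
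  \le\frac{121G}m+\frac12\sigma(g^2)+25m^2\cdot\frac{22G}m.\]
As $m\ge2$, this gives $\sigma(g^2)\le1200\,mG$. Since $\alpha$ is safe,
Lemma~\ref{lem:basic}(iv) completes the proof.
\end{proof}

We can now write down the energy. No diagonal matrix appears in it.

\begin{lemma}\label{lem:energy}
Suppose that all probes are accurate. Then each iteration of
Algorithm~\ref{alg:main} makes at most $75m^2$ probes, and for every $u\in\R^d$
the sequence
\[E_k=A_k\bigl(f(y^k)-f(u)\bigr)+\Phi(\theta^k,V^k)-\lr{\theta^k,u-x^0}\]
is nonincreasing.
\end{lemma}
\begin{proof}
The pair $(\theta^k,V^k)$ has $\la(q)\le55$. For $k=0$ this holds because $q=0$,
and afterwards it follows from Lemma~\ref{lem:shrink}. By
Lemma~\ref{lem:growth}, the second call of \Shrink{} starts with $\la(q)\le606$,
so it makes at most $100m$ probes. Together with the first call, this is at most
$75m^2$.

By convexity of $f$ and the definition of $x^k$,
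\begin{align*}
  A_{k+1}f(x^k)-A_kf(y^k)-a_kf(u)
  &\le\lr{g^k,A_k(x^k-y^k)+a_k(x^k-u)}\\
  &=a_k\lr{g^k,z^k-u}.
\end{align*}
Lemma~\ref{lem:descent} gives
\[A_{k+1}f(y^{k+1})\le A_{k+1}f(x^k)-\frac{A_{k+1}}{2400\,m}\,\sigma\bigl((g^k)^2\bigr).\]
Lemma~\ref{lem:growth} with $\Delta=-a_kg^k$, followed by
Lemma~\ref{lem:shrink}, gives
\[\Phi(\theta^{k+1},V^{k+1})\le\Phi(\theta^k,V^k)-a_k\lr{g^k,z^k-x^0}
  +1000\,ma_k^2\,\sigma\bigl((g^k)^2\bigr).\]
Also, $-\lr{\theta^{k+1}-\theta^k,u-x^0}=a_k\lr{g^k,u-x^0}$. When we add these
four relations, the inner products with $g^k$ cancel, and we obtain
\[E_{k+1}-E_k\le\Bigl(1000\,ma_k^2-\frac{A_{k+1}}{2400\,m}\Bigr)\sigma\bigl((g^k)^2\bigr).\]
We have $A_{k+1}=\frac{(k+1)(k+2)}{2Cm^2}\ge\frac12Cm^2a_k^2$ and
$C\ge4.8\cdot10^6$. Hence the right-hand side is nonpositive.
\end{proof}

\begin{theorem}\label{th:main}
Let $f$ be convex with a majorant $H$ that satisfies \eqref{eq:norm}. With
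probability at least $1-\eta$, the iterates of Algorithm~\ref{alg:main} satisfy
\begin{equation}\label{eq:rate}
  f(y^k)-f(u)\le\frac{Cm^2\,\n{u-x^0}_D^2}{k^2}
\end{equation}
simultaneously for all $k\ge1$, all $u\in\R^d$ and all diagonal $D\succeq H$. On
the same event, the first $k$ iterations use $k$ gradients and
$\cO\bigl(km^3\log(dmk/\eta)\bigr)$ products with $H$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:probe}, all probes are accurate with probability at least
$1-\eta$. On this event, Lemma~\ref{lem:energy} gives $E_k\le E_0=0$. By
Lemmas~\ref{lem:dominate} and~\ref{lem:basic}(iii) and Young's inequality,
\[\Phi(\theta^k,V^k)-\lr{\theta^k,u-x^0}
  \ge\tfrac12\n{\theta^k}_{D^{-1}}^2-\lr{\theta^k,u-x^0}
  \ge-\tfrac12\n{u-x^0}_D^2.\]
Thus $f(y^k)-f(u)\le\n{u-x^0}_D^2/(2A_k)$, and $2A_k\ge k^2/(Cm^2)$. There are at
most $75m^2k$ probes, each of which costs $\cO(m\log(dmk/\eta))$ products.
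\end{proof}

\begin{remark}
Consider a quadratic with $I\preceq H\preceq(1+d^3)I$, the same range as in
Theorem~\ref{th:lower}. Then $m=\cO(\log d)$ and every product is a gradient
difference. So polylogarithmically many gradients give
$f(y^k)-f(u)\le\frac1{64}\n{u-x^0}_D^2$. Theorems~\ref{th:lower}
and~\ref{th:main} therefore separate quadratics from general smooth strongly
convex functions in the same oracle model.
\end{remark}

\section{Linear convergence}\label{sec:linear}

Suppose now that $f$ has a minimizer $x^*$ with value $f_*$, and that for some
diagonal $D\succeq H$ and some $\kappa\ge1$,
\begin{equation}\label{eq:growth}
  f(x)-f_*\ge\frac1{2\kappa}\n{x-x^*}_D^2\qquad\forall x.
\end{equation}
Neither $D$ nor $\kappa$ is known, so we restart with doubling lengths. Given
$\e\in(0,\frac12]$, let $r=\lceil\log_2\frac1\e\rceil$. Stage $i=0,1,\dots$
begins at $x^0$ and runs Algorithm~\ref{alg:main} $r$ times, for $2^i$ iterations
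each. Within a stage, each run starts from the last point $y$ of the previous
run. Among the final points of the stages, we keep the one with the smallest
value of $f$. Probes are numbered consecutively across all runs.

\begin{theorem}\label{th:linear}
Under \eqref{eq:norm} and \eqref{eq:growth}, with probability at least $1-\eta$
the restarted method holds a point $y$ with
$f(y)-f_*\le\e\,(f(x^0)-f_*)$ after
\[N=\cO\bigl(m\sqrt\kappa\,\log\tfrac1\e\bigr)\]
gradients and $\cO\bigl(Nm^3\log(dN/\eta)\bigr)$ products with $H$.
\end{theorem}
\begin{proof}
On the event that all probes are accurate, \eqref{eq:rate} holds in every run.
Let $K=2m\sqrt{C\kappa}$, and consider a run of length at least $K$ from a point
$x$. By \eqref{eq:rate} with $u=x^*$ and by \eqref{eq:growth}, its output
satisfies
\[f(y)-f_*\le\frac{Cm^2\cdot2\kappa}{K^2}\bigl(f(x)-f_*\bigr)
  =\frac12\bigl(f(x)-f_*\bigr).\]
So the first stage with $2^i\ge K$ produces the required point. It ends after at
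most $2^{i+1}r\le4Kr$ iterations in total. Products are counted as in
Theorem~\ref{th:main}.
\end{proof}

\begin{corollary}\label{cor:system}
Let $H\succ0$ satisfy \eqref{eq:norm}, and let $Hx^*=\beta$ for a given vector
$\beta$. With probability at least $1-\eta$, the restarted method finds $y$ with
$\n{y-x^*}_H^2\le\e\n{x^0-x^*}_H^2$ using
\[\cO\left(\sqrt{\kappa_*}\,\log\tfrac1\e\cdot m^4
  \log\frac{dm\kappa_*\log(2/\e)}{\eta}\right)\]
products with $H$. If the diagonal of $H$ is known, then $m=\cO(\log d)$.
\end{corollary}
\begin{proof}
For $f(x)=\frac12\lr{Hx,x}-\lr{\beta,x}$ we have
$f(x)-f_*=\frac12\n{x-x^*}_H^2$. Hence \eqref{eq:growth} holds with
$\kappa=\kappa_*$. One product gives both the gradient and the value of $f$.
\end{proof}

Theorem~\ref{th:main} allows singular $H$ and arbitrary $u$. This lets us replace
the coordinate vectors by any overcomplete family, for instance by the basis
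vectors of several grids.

\begin{corollary}
Let $H\succ0$, and let $B\in\R^{d\times n}$ have nonzero columns $B_j$ with known
values $\n{B_j}_H$. Suppose that for some unknown weights $\gamma_j>0$, the
matrix $P=\sum_j\gamma_jB_jB_j^\top$ satisfies
$\kappa^{-1}H^{-1}\preceq P\preceq H^{-1}$. Then the conclusion of
Corollary~\ref{cor:system} holds with $\kappa$ in place of $\kappa_*$, with $n$
in place of $d$, and with $m=\cO(\log n)$, where we count products with $H$, $B$
and $B^\top$.
\end{corollary}
\begin{proof}
Take $f$ as in the previous proof. In a run that starts from $x$, apply
Algorithm~\ref{alg:main} to $\zeta\mapsto f(x+B\zeta)$, starting from $\zeta=0$.
This function has the majorant $B^\top HB$, whose diagonal is known. Let
$D=\Diag(\gamma)^{-1}$. Then $D\succeq B^\top HB$, because
\[\la_{\max}(D^{-1/2}B^\top HBD^{-1/2})=\la_{\max}(H^{1/2}PH^{1/2})\le1.\]
The vector $u=D^{-1}B^\top P^{-1}(x^*-x)$ satisfies $x+Bu=x^*$ and
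\[\n u_D^2=\n{x^*-x}_{P^{-1}}^2\le\kappa\n{x^*-x}_H^2=2\kappa\bigl(f(x)-f_*\bigr).\]
The proof of Theorem~\ref{th:linear} now applies without change.
\end{proof}

\begin{remark}\label{rem:nonquad}
Let $f$ be twice differentiable, with $\kappa^{-1}D\preceq\nabla^2f(x)\preceq D$
for all $x$ and an unknown diagonal $D$. Suppose we know $\omega$ such that
$\nabla^2f(x)\preceq\omega\nabla^2f(x^0)$ for all $x$. Then
$H=\omega\nabla^2f(x^0)$ is a majorant, and \eqref{eq:growth} holds with
$\omega D$ and $\omega\kappa$. Theorem~\ref{th:linear} gives
$\tO(\sqrt{\omega\kappa})$ gradients and Hessian-vector products. The value
$\omega=\kappa$ is always valid, and $\omega=1$ is valid for quadratics.
\end{remark}

\section{Literature and discussion}\label{sec:lit}

\paragraph{Diagonal preconditioning.} The search for the best diagonal scaling
goes back to Forsythe and Straus~\cite{FS} and van der Sluis~\cite{vdS}. For
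algorithms that compute it, see~\cite{JLM,QGHYZ}. The closest works to ours
are~\cite{JLM}, \cite{KPSH} and~\cite{GCYU}, whose bounds were listed in the
introduction. To our knowledge, no earlier method that uses only gradients or
matrix-vector products attains the rate $\tO(\sqrt{\kappa_*})$ independently of
the dimension, even for quadratics.

\paragraph{Coordinate descent.} The access model matters. If the rows of $H$ are
available individually, accelerated coordinate descent~\cite{N12,LS} solves the
system in $\cO(d\sqrt{\kappa_*}\log\frac1\e)$ coordinate updates, because
$H\succeq\kappa_*^{-1}\Diag(H_{11},\dots,H_{dd})$. We do not improve on its
arithmetic cost for an explicitly stored matrix. Those updates are sequential,
however, and each of them costs a full product when $H$ is only an operator. Our
method needs $\tO(\sqrt{\kappa_*})$ products, coordinatewise operations, inner
products and medians in total.

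\paragraph{Adaptive stepsizes.} The combination of a growth bound with observed
curvature, analyzed through an energy that contains no smoothness constant, is
due to Malitsky and Mishchenko~\cite{MM20,MM23}. Accelerated methods that adapt
to unknown scalar constants include~\cite{LL,BK,JTZ}. Their guarantees are stated
in a fixed norm.

\paragraph{Borrowed tools.} The coupling of a gradient step with a dual averaging
step in Algorithm~\ref{alg:main} is Nesterov's~\cite{N05}; see also~\cite{AZO}.
The function $\theta^{2m}/V^{m-1}$ is a polynomial relative of the potentials
used in comparator-adaptive online learning~\cite{OP,CO}. Those methods can also
be run coordinatewise, but they assume a bound on each gradient in advance. Our
probes remove the need for such a bound. Trace potentials, Gaussian sketches and
Lieb--Thirring type inequalities are familiar from width-independent solvers for
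packing semidefinite programs~\cite{ALO,JLT}, and Lemma~\ref{lem:descent} is a
crude solver of that kind. The point specific to our analysis is
Lemma~\ref{lem:round}(i). It lets us reduce stepsizes in the middle of an
accelerated run without increasing the energy, so that no restart is needed. The
function in the Appendix combines the maximum of Nemirovsky and Yudin~\cite{NY}
with local smoothing as in~\cite{GN}.

\paragraph{Limitations.} Our results concern complexity. The constants and the
logarithmic factors are large, we have not studied rounding errors, and we report
no experiments. Also, Theorem~\ref{th:lower} rules out \eqref{eq:goal} for
general convex functions, but it does not rule out a bound in terms of $\kappa$
alone. In the setting of Remark~\ref{rem:nonquad} with no information on
$\omega$, we do not know whether $\tO(\sqrt\kappa)$ is attainable.

\section*{Appendix}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
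\emph{The functions.} Let $k=\lfloor d/16\rfloor$. Draw a uniformly random set
$J\subset\{1,\dots,d\}$ of size $k$. Independently, draw $b_1,\dots,b_d$
independent and uniform on $[0,\frac14]$. For $T\subset\{1,\dots,d\}$, define
\begin{gather*}
  \psi_T(x)=d\cdot\max\Bigl\{0,\ \max_{j\in T}(x_j-b_j)\Bigr\},\qquad
  e_T(x)=\min_y\Bigl\{\psi_T(y)+\frac{d^3}2\n{y-x}^2\Bigr\},\\
  f_T(x)=\tfrac12\n{x-\one}^2+e_T(x).
\end{gather*}
The function $e_T$ is convex and $d^3$-smooth, and it depends only on the
coordinates in $T$. Hence $f=f_J$ is $1$-strongly convex, and it has the diagonal
majorant $D$ with $D_{jj}=1+d^3$ for $j\in J$ and $D_{jj}=1$ otherwise.

Since $\psi_T$ is $d$-Lipschitz, the minimizer $y$ in the definition of $e_T(x)$
satisfies $\n{y-x}\le d^{-2}$. Moreover, $\nabla e_T(x)=d^3(x-y)$ and
\[\max\{0,\ \psi_T-\tfrac1{2d}\}\le e_T\le\psi_T.\]
Let $u$ be the indicator vector of the complement of $J$. Then $\psi_J(u)=0$, so
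\begin{equation}\label{eq:u}
  f(u)=\frac k2\le\frac d{32},\qquad\n u_D^2\le d.
\end{equation}

\emph{A simulated run.} Fix the internal randomness of the method, and start
from $T_0=\emptyset$. When the method queries $x^t$, let $j_t$ maximize
$x^t_j-b_j$ over $j\in J\setminus T_{t-1}$, with ties going to the smallest
index. Set $T_t=T_{t-1}\cup\{j_t\}$, and answer with the value and the gradient
of $f_{T_t}$. Suppose that
\begin{equation}\label{eq:margin}
  x_i^t-b_i<x^t_{j_t}-b_{j_t}-2d^{-2}\qquad\forall i\in J\setminus T_t.
\end{equation}
Then $\psi_{T_t}=\psi_J$ on the closed ball of radius $d^{-2}$ around $x^t$. This
ball contains the minimizers that define $e_{T_t}(x^t)$ and $e_J(x^t)$, so they
coincide, and the answer is correct for $f$.

Fix $J$, an index $i\in J$ and a step $t\le K$. If \eqref{eq:margin} fails for
this $i$ and $t$, then $i\notin T_t$. So the simulation with $J\setminus\{i\}$ in
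place of $J$ has the same first $t$ queries and indices. That simulation is well
defined because $K<k$, and it does not depend on $b_i$. Failure places
$x_i^t-b_i$ between $x^t_{j_t}-b_{j_t}-2d^{-2}$ and $x^t_{j_t}-b_{j_t}$. It thus
confines $b_i$ to an interval of length $2d^{-2}$ determined by that simulation,
which has probability at most $8d^{-2}$. By a union bound, the simulated run
equals the real one with probability at least $1-8kK/d^2\ge\frac{31}{32}$.

\emph{Counting.} Now fix $b$ as well. The output $\hat x$ of the simulated run is
determined by $(j_1,\dots,j_K)$, so it takes at most $d^K$ values as $J$ varies.
Let $U(\hat x)=\{j\colon\hat x_j\ge\frac12\}$. A fixed set with more than $d/2$
elements is disjoint from $J$ with probability at most $2^{-k}$. Hence, except
with probability $d^K2^{-k}\le\frac14$, one of the following holds:
\begin{enumerate}[(i)]
\item $|U(\hat x)|\le d/2$, and then
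  $f(\hat x)\ge\frac12\n{\hat x-\one}^2\ge\frac d{16}$;
\item $U(\hat x)$ meets $J$, and then
  $f(\hat x)\ge e_J(\hat x)\ge\frac d4-\frac1{2d}\ge\frac d{16}$.
\end{enumerate}
Together with \eqref{eq:u}, this shows that the real run satisfies
$f(\hat x)-f(u)\ge\frac d{32}\ge\frac1{32}\n u_D^2$ with probability at least
$1-\frac14-\frac1{32}>\frac12$. This probability is over $J$, $b$ and the
randomness of the method. By averaging, the same bound holds for some fixed $J$
and $b$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ALO} Z. Allen-Zhu, Y. T. Lee, and L. Orecchia. Using optimization to
obtain a width-independent, parallel, simpler, and faster positive SDP solver.
\emph{SODA}, 2016.

\bibitem{AZO} Z. Allen-Zhu and L. Orecchia. Linear coupling: an ultimate
unification of gradient and mirror descent. \emph{ITCS}, 2017.

\bibitem{BK} E. Borodich and D. Kovalev. Nesterov finds GRAAL: optimal and
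adaptive gradient method for convex optimization. arXiv:2507.09823, 2025.

\bibitem{CO} A. Cutkosky and F. Orabona. Black-box reductions for parameter-free
online learning in Banach spaces. \emph{COLT}, 2018.

\bibitem{ENV} A. Ene, H. L. Nguyen, and A. Vladu. Adaptive gradient methods for
constrained convex optimization and variational inequalities. \emph{AAAI}, 2021.

\bibitem{FS} G. E. Forsythe and E. G. Straus. On best conditioned matrices.
\emph{Proc. Amer. Math. Soc.} 6, 1955.

\bibitem{GCYU} W. Gao, Y.-C. Chu, Y. Ye, and M. Udell. Gradient methods with
online scaling. \emph{COLT}, 2025.

\bibitem{GN} C. Guzm\'an and A. Nemirovski. On lower complexity bounds for
large-scale smooth convex optimization. \emph{J. Complexity} 31, 2015.

\bibitem{JLM} A. Jambulapati, J. Li, C. Musco, K. Shiragur, A. Sidford, and
K. Tian. Structured semidefinite programming for recovering structured
preconditioners. \emph{NeurIPS}, 2023.

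\bibitem{JLT} A. Jambulapati, J. Li, and K. Tian. Robust sub-Gaussian principal
component analysis and width-independent Schatten packing. \emph{NeurIPS}, 2020.

\bibitem{JTZ} L. Jiang, K. Tang, and Z. Zhang. Optimal parameter-free first-order
methods for convex optimization with unknown growth and smoothness.
arXiv:2607.11878, 2026.

\bibitem{KPSH} F. Kunstner, V. S. Portella, M. Schmidt, and N. Harvey. Searching
for optimal per-coordinate step-sizes with multidimensional backtracking.
\emph{NeurIPS}, 2023.

\bibitem{LS} Y. T. Lee and A. Sidford. Efficient accelerated coordinate descent
methods and faster algorithms for solving linear systems. \emph{FOCS}, 2013.

\bibitem{LL} T. Li and G. Lan. A simple uniformly optimal method without line
search for convex optimization. arXiv:2310.10082, 2023.

\bibitem{LT} E. H. Lieb and W. E. Thirring. Inequalities for the moments of the
eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev
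inequalities. In \emph{Studies in Mathematical Physics}, Princeton, 1976.

\bibitem{MM20} Y. Malitsky and K. Mishchenko. Adaptive gradient descent without
descent. \emph{ICML}, 2020.

\bibitem{MM23} Y. Malitsky and K. Mishchenko. Adaptive proximal gradient method
for convex optimization. arXiv:2308.02261, 2023.

\bibitem{NY} A. S. Nemirovsky and D. B. Yudin. \emph{Problem Complexity and
Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{N05} Y. Nesterov. Smooth minimization of non-smooth functions.
\emph{Math. Program.} 103, 2005.

\bibitem{N12} Y. Nesterov. Efficiency of coordinate descent methods on huge-scale
optimization problems. \emph{SIAM J. Optim.} 22, 2012.

\bibitem{OP} F. Orabona and D. P\'al. Coin betting and parameter-free online
learning. \emph{NeurIPS}, 2016.

\bibitem{QGHYZ} Z. Qu, W. Gao, O. Hinder, Y. Ye, and Z. Zhou. Optimal diagonal
preconditioning. arXiv:2209.00809, 2022.

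\bibitem{vdS} A. van der Sluis. Condition numbers and equilibration of matrices.
\emph{Numer. Math.} 14, 1969.

\bibitem{W} M. J. Wainwright. \emph{High-Dimensional Statistics}. Cambridge
University Press, 2019.

\end{thebibliography}

\end{document}
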